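\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Uniqueness with general measure data]{Uniqueness of renormalized solutions to the degenerate parabolic $p$-Laplace equation with general measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Nonlinear parabolic equations $\cdot$ Measure data $\cdot$ Renormalized solutions $\cdot$ Uniqueness}
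\subjclass[2020]{35K92 $\cdot$ 35R06 $\cdot$ 35A02}

\begin{abstract}
We prove that, for every $p>2$ and in every dimension, the problem
$$
\begin{cases}
u_t-\Delta_p u=\mu & \text{in }(0,T)\times\Omega,\\
u=u_0 & \text{on }\{0\}\times\Omega,\\
u=0 & \text{on }(0,T)\times\partial\Omega
\end{cases}
$$
has exactly one renormalized solution whenever $\mu$ and $u_0$ are nonnegative bounded measures. Nothing is assumed on the singular part of $\mu$ or on its dependence on time. The solution depends continuously on the data in the narrow topology.
\end{abstract}

\maketitle

\section{Introduction}

Given a bounded open set $\Omega\subset\R^N$, $N\ge1$, a time $T>0$ and an exponent $p>2$, we study
\begin{equation}\label{pb}
\begin{cases}
u_t-\Delta_p u=\mu & \text{in }Q=(0,T)\times\Omega,\\
u=u_0 & \text{on }\{0\}\times\Omega,\\
u=0 & \text{on }(0,T)\times\partial\Omega,
\end{cases}
\end{equation}
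where $\mu$ and $u_0$ are nonnegative bounded Radon measures.

Distributional solutions were constructed in \cite{BG}. When $u_0\in L^1(\Omega)$ and $\mu$ vanishes on sets of zero parabolic capacity, renormalized solutions exist and are unique \cite{DPP,PPP}. For general $\mu$, existence of renormalized solutions is due to Petitta \cite{P} and, in a formulation based on truncations, to Petitta and Porretta \cite{PP}. Superparabolic solutions were obtained in \cite{KLP}. Stability up to subsequences was proved in \cite{BVN}, where uniqueness is recorded as open. For singular data, the closest uniqueness result we know is that of Kamin and V\'azquez \cite{KV}, for an initial Dirac mass in $\R^N$ and no source. For the stationary question see \cite{DMOP,PV}.

We prove that uniqueness holds for all nonnegative data (Theorem \ref{main}). This follows from a local inequality of Kato type (Theorem \ref{kato}): if two supersolutions have the same measure $\tau$, then the measure of their minimum is at least $\tau$.

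If that inequality fails, a blow-up produces supersolutions $U,V$ such that $(U-V)^+$ and $(U-V)^-$ are fed by the same source and never cancel. No strong comparison principle is available to exclude this, since the equation has finite speed of propagation and waiting times. Nor can one compare $U$ with multiples of $V$, since the equation is not homogeneous and rescaling time moves the source.

Our main point is that $U\wedge V$ \emph{cannot decrease in time} on a fixed interface between $\{U>V\}$ and $\{U<V\}$ (Proposition \ref{nofall}). The running minimum in time is $p$-superharmonic in space, and its energy is monotone. This forces a decrease to take place at points of Lipschitz contact, and a logarithmic estimate shows that there are too few sources near such points to carry it. The large values of $U\wedge V$ therefore persist, and they support a \emph{stationary} supersolution. Its multiples are again supersolutions, and comparison with them gives a contradiction.

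Several devices are borrowed. The combination of blow-up and Liouville theorems follows \cite{Si}, and Lemma \ref{flat} is in the spirit of \cite{Sa}. The logarithmic estimate is of Moser type, and the contact argument is modelled on that of Alexandrov, Bakelman and Pucci. Weighted second derivatives were used to cross the critical set in \cite{DS}. The quotient estimate in the last step is of the kind introduced in \cite{DiSa}.

Section \ref{prel} collects facts on supersolutions, and Section \ref{stat} contains the definition of solution and the main results. In Section \ref{red} we reduce the problem to the nonexistence of two-phase pairs, which are studied in Sections \ref{struct} and \ref{fall}. The proof is completed in Section \ref{end}. Section \ref{further} gives some consequences.

\section{Preliminaries on supersolutions}\label{prel}

We write $z=(t,x)$, $a(\xi)=|\xi|^{p-2}\xi$ and $T_k(s)=\max(-k,\min(s,k))$. Suprema and infima of measurable functions are essential ones, and $V_*$ is the essential lower limit of $V$. Given $U$ and $V$, we always set
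$$
W=U-V,\quad m=U\wedge V,\quad F=a(\nabla U)-a(\nabla V),\quad G=|\nabla U|+|\nabla V|,
$$
so that
\begin{equation}\label{mono}
|F|\le CG^{p-2}|\nabla W|,\qquad F\cdot\nabla W\ge cG^{p-2}|\nabla W|^2\ge c|\nabla W|^p .
\end{equation}

\subsection{Compactness and minima}

\begin{definition}
A \emph{supersolution} in an open set $\cO\subset\R^{1+N}$ is a function $V$, locally bounded below and locally in $L^\infty_tL^1_x$, such that for every $k$ the function $v=V\wedge k$ is locally in $L^p_tW^{1,p}_x$ and satisfies $v_t-\Delta_pv\ge0$ in distributions.
\end{definition}

When we test such inequalities with functions of bounded supersolutions, the computation is justified by mollification, or by Steklov averages if the test function reaches the lateral boundary. The next lemma is essentially known; see \cite{KL,KLP,K1}.

\begin{lemma}\label{comp}
Let $V_n$ be supersolutions in $\cO$, locally bounded in $L^\infty_tL^1_x$ uniformly in $n$.
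\begin{enumerate}
\item[(i)] On compact sets, $V_n\ge-C$, the functions $|\nabla V_n|^p(1+|V_n|)^{-1-\delta}$ are bounded in $L^1$ for every $\delta>0$, and $V_n,\nabla V_n$ are bounded in $L^q$ for some $q>p-1$. Hence
$$\mu[V_n]:=\partial_tV_n-\Delta_pV_n=\lim_{k\to\infty}\mu[V_n\wedge k]$$
is a nonnegative measure with locally bounded mass.
\item[(ii)] Along a subsequence, $V_n\to V$ and $\nabla V_n\to\nabla V$ a.e.\ and in $L^{p-1}_{\rm loc}$, where $V$ is a supersolution. Thus $\mu[V_n]\rightharpoonup\mu[V]$.
\item[(iii)] If $V\ge\varphi$ with $\varphi$ continuous, then $V_n\ge\varphi-o(1)$ locally uniformly. For large $n$, the local $L^\infty_tL^1_x$ norms of $V_n$ are bounded in terms of those of $V$. If $V$ is an affine function of $x$, then $V_n\to V$ locally in $L^\infty_tL^1_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lower bound is the local estimate for the subsolution $V_n^-$ in \cite[Ch.~V, \S4]{DiB}. We may thus assume $V_n\ge1$. Testing the inequality for $v=V_n\wedge k$ with $v^{-\delta}\eta^p$, for small $\delta$, gives
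$$
\int|\nabla v|^pv^{-1-\delta}\eta^p\le C\int\big(v^{p-1-\delta}|\nabla\eta|^p+v|\eta_t|\big).
$$
The first term on the right is absorbed by the Gagliardo--Nirenberg inequality for $v^{(p-1-\delta)/p}$ and iteration over nested cylinders. The same inequality bounds $v$ in $L^{p-1-\delta+p/N}$, and H\"older's inequality completes (i).

The truncations are compact in $L^1_{\rm loc}$ by the Aubin--Simon lemma. Their gradients are Cauchy in measure, as one sees by testing the difference of two equations with $\eta\,T_\delta(V_n\wedge k-V_l\wedge k)$. This gives (ii).

If $V\ge c$ in a cylinder, then $(c-V_n)^+$ are uniformly bounded subsolutions tending to zero in $L^1$, hence locally uniformly \cite[Ch.~V, \S4]{DiB}. This is the first assertion of (iii). The others follow from it, because the equation controls the total variation of $t\mapsto\int V_n\eta\,dx$, and this variation tends to zero if $V$ is affine.
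\end{proof}

Convergence of supersolutions will always mean the convergence in (ii), together with the uniform local bound in $L^\infty_tL^1_x$.

\begin{lemma}\label{min}
If $U,V$ are supersolutions, so is $U\wedge(V+s)$ for all $s\in\R$. The measures $\tau_s=\mu[U\wedge(V+s)]$ are weakly continuous in $s$, and
\begin{equation}\label{k0}
\int_\R\varphi(s)\,\tau_s\,ds\ge\varphi(W)\,F\cdot\nabla W\qquad\text{for all }0\le\varphi\in C_c(\R).
\end{equation}
\end{lemma}

\begin{proof}
The function $\Phi(U,V)=\int\varphi(s)\,U\wedge(V+s)\,ds$ has the nonnegative derivatives $\Phi_U=\int_W^\infty\varphi$ and $\Phi_V=\int_{-\infty}^W\varphi$. For bounded $U,V$, multiplying the two inequalities by them gives
$$
\partial_t\Phi-\dive\big(\Phi_Ua(\nabla U)+\Phi_Va(\nabla V)\big)\ge\varphi(W)F\cdot\nabla W,
$$
which is \eqref{k0}. Letting $\varphi$ concentrate shows that $\tau_s\ge0$. The general case follows by truncation, Lemma \ref{comp} and Fatou's lemma.
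\end{proof}

\subsection{Lower bounds}

We have $V=V_*$ a.e.\ \cite{K2}. We use the weak Harnack inequality of \cite[Theorem 1.1]{K1} in the following form: there are $c_0,C_0>0$ such that, if $V\ge0$ is a supersolution in $(t_1,t_2)\times B_{8R}$, then for a.e.\ $s\in(t_1,t_2)$ and all $A>0$
\begin{equation}\label{wh}
\fint_{B_R}V(s)\ge A\ \Longrightarrow\ V\ge c_0A\ \text{ on }\Big(s+\frac\theta2,\min(s+\theta,t_2)\Big)\times B_R,
\end{equation}
where $\theta=C_0A^{2-p}R^p$. To get this form, truncate $V$ so that its mean equals $A$, and continue it beyond $t_2$ by the constant at which it was truncated.

\begin{lemma}\label{low}
\begin{enumerate}
\item[(i)] Let $V\ge0$, $V\not\equiv0$, be a supersolution in $\R^{1+N}$. Then $\{V_*(t,\cdot)>0\}$ increases with $t$, and eventually contains any given ball.
\item[(ii)] Let $V\ge-|x|$ be a supersolution in $(-1,0)\times B_1$ whose infimum over $(-\rho^2,0)\times B_\rho$ is at most $\rho$. Then
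$$\fint_{B_{2r}}|V(-r^2,x)|\,dx\le Cr\qquad\text{for a.e. }r\in(2\rho,c).$$
\item[(iii)] Let $\ell$ be a nonconstant affine function of $x$. Let $V_n\to V$ in $\{t<0\}$, with $V_n\ge\ell-o(1)$ on bounded subsets of $\{t<0\}$. If $V\not\equiv\ell$, then $V_n\ge\ell+c$ on $(-c,0)\times B_3$ for some $c>0$ and all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{wh} by varying $A$ and $R$.

For (ii), apply \eqref{wh} to $V+8R$ with $s=-r^2$ and $A=MR$. Here $R$ is determined by $\theta=\frac32r^2$, and $M$ is so large that $c_0M\ge10$ and $R\ge2r$. A mean larger than $A$ would give $V\ge2R>\rho$ on $(-r^2/4,0)\times B_R$, which is excluded.

For (iii), lower semicontinuity and Lemma \ref{comp}(iii) give $V_n\ge\ell+c$ near some point $(t_0,x_0)$ with $t_0<0$. Solve $\psi_t=\dive(Da(\nabla\ell)\nabla\psi)$ for $t>t_0$ in a large ball, with zero lateral data and a small smooth bump at $x_0$ as initial datum. Subtract from $\psi$ a small multiple of $t-t_0$, keeping it positive on $[t_0/2,0]\times\overline B_3$. Then $\ell+\eps\psi$ is a subsolution for small $\eps$, and comparison gives $V_n\ge\ell+\eps\psi-o(1)$.
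\end{proof}

\subsection{Solutions and scaling}\label{scal}

A supersolution with $\mu[V]=0$ is a weak solution. To see this, assume $V\ge1$ locally. Since $\mu[V\wedge k]\to0$ in mass on compact sets, we may test with $(V\wedge L)^{s'}\eta$. Letting $L\to\infty$ gives, for $s'>0$,
$$
\int V^{s'-1}|\nabla V|^p\eta\le C\int_{\operatorname{supp}\eta}\big(V^{1+s'}+V^{s'}|\nabla V|^{p-1}\big).
$$
If $V^{s-1}|\nabla V|^p\in L^1_{\rm loc}$, then $V\in L_{\rm loc}^{p-1+s+p/N}$, and the right side is finite for $s'=s+1/N$. Starting from $s=-1/(2N)$, we reach $\nabla V\in L^p_{\rm loc}$ in finitely many steps.

Weak solutions are locally bounded, and $\nabla V$ is locally H\"older continuous with an exponent $\alpha_0(N,p)\in(0,1)$. The bounds depend only on the local $L^\infty_tL^1_x$ norm \cite[Ch.~V, VIII, IX]{DiB}. Solutions are smooth where $\nabla V\ne0$, and $|\nabla V|^{(p-2)/2}\nabla V$ is locally in $L^2_tW^{1,2}_x$; in particular $V_t\in L^2_{\rm loc}$ (see \cite{DiB,L}).

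Fix $\alpha\in(0,\alpha_0)$ with $\alpha(p-2)\le1$. For $\lambda>0$ and $\beta\in\{\frac12,1+\alpha\}$ put
$$
\omega(r)=\lambda r^\beta,\qquad P_r(t,x)=\big(t-\omega(r)^{2-p}r^p,\ t+\omega(r)^{2-p}r^p\big)\times B_r(x).
$$
Since $\gamma=p-\beta(p-2)\ge1$, these cylinders are the balls of a metric. \emph{Rescaling $P_r(t,x)$} means replacing $V$ by $\omega^{-1}V(t+\omega^{2-p}r^p\,\cdot\,,x+r\,\cdot\,)$, with $\omega=\omega(r)$. Measures are transported accordingly and divided by $\omega r^N$. This preserves the equation, and maps $P_{Rr}$ onto
$$K_R=(-R^\gamma,R^\gamma)\times B_R.$$

The gradient estimate, applied to $K_R$ rescaled with $R\to\infty$, gives a \emph{Liouville theorem}. An entire solution with $\sup_{|t|<R^\gamma}\fint_{B_R}|V|\le CR^\beta$ for $R\ge1$ is constant if $\beta=\frac12$, and is an affine function of $x$ if $\beta=1+\alpha$.

\section{Renormalized formulation and main results}\label{stat}

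Let $\cM^+$ be the set of nonnegative bounded Radon measures on $[0,T)\times\Omega$. From now on we include the initial datum in $\mu\in\cM^+$, as its part $\delta_0\otimes u_0$. Tight (or narrow) convergence means convergence against $C(\overline Q)$.

\begin{definition}\label{ren}
A function $u\in L^1(Q)$ is a \emph{renormalized solution} of \eqref{pb} if $T_k(u)\in L^p(0,T;W^{1,p}_0(\Omega))$ for all $k>0$, and there are $\mu^k\in\cM^+$, converging tightly to $\mu$ as $k\to\infty$, such that
$$
-\int_QT_k(u)\varphi_t+\int_Qa(\nabla T_k(u))\cdot\nabla\varphi=\int\varphi\,d\mu^k\qquad\forall\varphi\in C_c^\infty([0,T)\times\Omega).
$$
\end{definition}

\begin{remark}
In \cite{PP} the datum $u_0$ is integrable, and one asks that $\mu^k=\mu_d+\nu^k+\delta_0\otimes T_k(u_0)$. Here $\mu_d$ is the diffuse part of the source, and $\nu^k\ge0$ tends tightly to its singular part. We keep only the sign and the limit of the sum. Our class thus contains that of \cite{PP}, and uniqueness applies to both.
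\end{remark}

\begin{theorem}\label{main}
Let $p>2$. For every $\mu\in\cM^+$, problem \eqref{pb} has exactly one renormalized solution.
\end{theorem}

\begin{theorem}\label{kato}
Let $p>2$, and let $U,V$ be supersolutions in an open set with $\mu[U]=\mu[V]$. Then $\mu[U\wedge V]\ge\mu[U]$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{kato}]
We extend all functions by zero to $t<0$.

Existence is obtained as in \cite{PP}. Let $0\le\mu_n\in C_c^\infty(Q)$ tend tightly to $\mu$, and let $u_n$ be the corresponding weak solutions. Testing with truncations gives
\begin{equation}\label{apr}
\|u_n\|_{L^\infty_tL^1_x}\le\|\mu_n\|,\qquad\int_Q|\nabla T_k(u_n)|^p\le k\|\mu_n\|,\qquad\|\mu[u_n\wedge k]\|\le\|\mu_n\|.
\end{equation}
A limit $u$ given by Lemma \ref{comp} has $\mu[u]=\mu$ and $\|\mu[u\wedge k]\|\le\|\mu\|$. Hence the convergence $\mu[u\wedge k]\rightharpoonup\mu$ is tight.

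For uniqueness, let $y_1\ge y_2$ be bounded supersolutions in $L^p_tW^{1,p}_0(\Omega)$ that vanish for $t<0$, and put $w=y_1-y_2$. Let $\eta\in C_c^\infty(\Omega)$ with $0\le\eta\le1$, and let $\psi(t)\ge0$ be smooth, nonincreasing and zero near $T$. Test the equation for $w$ with $\psi\eta$, and the inequality $w_t-\Delta_py_1+\Delta_py_2\le\mu[y_1]$ with $\psi(1-\eta)T_\delta(w)/\delta$. In the sum, the term containing $\nabla\eta$ carries the factor $1-T_\delta(w)/\delta$. It tends to zero with $\delta$, because $\nabla y_1=\nabla y_2$ a.e.\ on $\{w=0\}$. By monotonicity we obtain
\begin{equation}\label{bd}
-\int_Q\psi'w\le\int\psi\,d\mu[y_1]-\int\psi\eta\,d\mu[y_2].
\end{equation}

Let $u,v$ be renormalized solutions. The choice $y_1=0$, $y_2=T_k(u)\wedge0$ gives $u\ge0$. The choice $y_1=T_k(u)$, $y_2=0$ then gives $u\in L^\infty_tL^1_x$. So $u$, and likewise $v$, is a supersolution with measure $\mu$. Now take $y_1=u\wedge k$ and $y_2=u\wedge v\wedge k$, and let $k\to\infty$. By Theorem \ref{kato},
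$$
-\int_Q\psi'(u-v)^+\le\int\psi(1-\eta)\,d\mu .
$$
Letting $\eta\uparrow1$ gives $u\le v$, and we conclude by symmetry.
\end{proof}

\section{Reduction to two-phase pairs}\label{red}

In this section $\beta=\frac12$. We write $d\nu/d\tau$ for the density of the absolutely continuous part of $\nu$. For nonnegative measures, Fatou's lemma gives
\begin{equation}\label{fatou}
\nu_j\rightharpoonup\nu\quad\Longrightarrow\quad\frac{d\nu}{d\tau}\ge\liminf_j\frac{d\nu_j}{d\tau}\quad\tau\text{-a.e.}
\end{equation}
Given supersolutions $V_1,\dots,V_l$, put
$$
\osc(I\times B)=\sum_i\inf_{c\in\R}\ \sup_{t\in I}\fint_B|V_i(t,x)-c|\,dx .
$$
A point $z$ is \emph{tame} if, for some $\lambda$, we have $\osc(P_r(z))\le\omega(r)$ for all small dyadic $r$. Otherwise it is \emph{wild}.

\begin{lemma}\label{blow}
Let $\tau=\mu[V_1]$, and let $\mathcal N$ be a countable family of nonnegative Radon measures. For $\tau$-a.e.\ wild $z$ there are $\lambda_n\to\infty$ and $r_n\to0$ such that, after rescaling $P_{r_n}(z)$ with $\lambda=\lambda_n$:
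\begin{enumerate}
\item[(i)] up to additive constants, each $V_i$ converges to an entire supersolution $\bar V_i$, and $\bar\tau=\mu[\bar V_1]\ne0$;
\item[(ii)] each $\nu\in\mathcal N$ converges weakly to $\frac{d\nu}{d\tau}(z)\,\bar\tau$.
\end{enumerate}
Moreover, the restriction of $\tau$ to the wild points is singular with respect to Lebesgue measure.
\end{lemma}

\begin{proof}
We work locally, and add to $\mathcal N$ the measures $\mu[V_i]$ and Lebesgue measure. Let $R_r(z)$ be the box circumscribed to $P_r(z)$. For fixed $\lambda$ the shapes of these boxes are totally ordered. By Besicovitch's theorem \cite[Ch.~I]{Gu}, the associated centred maximal operator relative to $\tau$ is of weak type $(1,1)$, with a constant independent of $\lambda$.

Approximate $d\nu/d\tau$ in $L^1(\tau)$ by a continuous function, and the singular part of $\nu$ by its restriction to a compact $\tau$-null set. The weak type bound then shows that, as $\lambda\to\infty$,
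$$
\sup_{r\le\lambda^{-1/(2N+2)}}\frac{\big|\nu-\frac{d\nu}{d\tau}(z)\tau\big|(R_r(z))}{\tau(R_r(z))}\longrightarrow0\qquad\text{in $\tau$-measure.}
$$
Choose $\lambda_n$ so that this holds $\tau$-a.e.\ for all $\nu\in\mathcal N$.

For wild $z$, let $r_n$ be the largest dyadic radius, below a fixed one, with $\osc(P_{r_n}(z))>\omega(r_n)$. Since $\osc(P_r)\le Cr^{-N}$, we have $r_n\le C\lambda_n^{-1/(N+1)}$. After rescaling, $\osc(K_1)>1$, while $\osc(K_{2^j})\le2^{j/2}$ for each $j\ge1$ and large $n$. Lemma \ref{comp} gives entire limits along a subsequence, and (ii) follows. If $\bar\tau=0$, all the $\bar V_i$ are solutions, hence constants. By Lemma \ref{comp}(iii) this contradicts $\osc(K_1)>1$.

Finally, rescaled Lebesgue measure has density $\lambda_n^{1-p}r_n^{(p+1)/2}\to0$. So its derivative with respect to $\tau$ vanishes at $\tau$-a.e.\ wild point.
\end{proof}

\begin{definition}
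Let $0<f\le1$. Supersolutions $U,V$ with the same measure $\tau$ form a \emph{two-phase pair} (with defect $f$) if $\tau_0=(1-f)\tau$ and
\begin{equation}\label{tp}
\int_\R\varphi(s)(\tau_s-\tau_0)\,ds\ge\varphi(W)F\cdot\nabla W\qquad\text{for all }0\le\varphi\in C_c(\R).
\end{equation}
\end{definition}

This class is invariant under rescaling, under exchange of $U$ and $V$, and under addition of a common constant. It is closed under convergence. Since $W^+=U-m$ and $W^-=V-m$, we have
\begin{equation}\label{pm}
\partial_tW^\pm\mp\dive\big(\one_{\{\pm W>0\}}F\big)=f\tau .
\end{equation}

\begin{proposition}\label{def}
Let $\mu[U]=\mu[V]=\tau$ and $d_s=d\tau_s/d\tau$. Then $\tau$-a.e.\ $z$ with $d_0(z)<1$ is wild for the family $U,V$. Apply Lemma \ref{blow} to any finite family containing $U,V$, enlarging $\mathcal N$ if necessary. Then, for $\tau$-a.e.\ such $z$, the amplitudes $\omega_n=\lambda_nr_n^{1/2}$ tend to infinity. Along a subsequence the same constants can be subtracted from $U$ and $V$, and the limit is a two-phase pair with defect $1-d_0(z)$.
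\end{proposition}

In particular, \emph{the measure of a two-phase pair does not charge its tame points.}

\begin{proof}
Call $z$ harmless if $d_s(z)=1$ for all rational $s$ but at most one. By \eqref{fatou}, $d_0\ge1$ at $\tau$-a.e.\ harmless point.

\smallskip
{\it Step 1. Almost all tame points are harmless.} At a tame point $z$, the means of $U,V$ over $P_r(z)$ converge to values $U(z),V(z)$. Moreover $\Theta=|U-U(z)|+|V-V(z)|$ satisfies $\sup_t\fint_{B_r}\Theta\le Cr^{1/2}$ on $P_r(z)$. Let $E$ be a compact set of tame points on which these bounds are uniform and $U(z)-V(z)\le s-2\eps$.

For small $r$, cover $E$ with bounded overlap by cylinders $D$ centred on $E$, of radius $r$ and half-length $r^p$. Take cut-offs $\zeta_r$, supported in their union and equal to $1$ on $E$, with $r|\nabla\zeta_r|+r^p|\partial_t\zeta_r|\le C$. Let $\delta=1/(2pN)$ and
$$\nu=G^p(1+|U|+|V|)^{-1-\delta}\in L^1_{\rm loc}.$$
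In each $D$, with $\Theta$ defined by its centre, the function $w=(\Theta^{1-(1+\delta)/p}-\eps^{1-(1+\delta)/p})^+$ vanishes on half of a.e.\ time slice. The H\"older and Sobolev inequalities give
$$
\int_{D\cap\{\Theta>2\eps\}}\Theta^{(1+\delta)(p-1)}\le C\int_Dw^p\Theta^{p\delta}\le Cr^p\Big(\sup_t\fint_{B_r}\Theta\Big)^{p\delta}\int_D|\nabla w|^p=o(r^p)\,\nu(D).
$$
By H\"older's inequality again, $\int_{D\cap\{\Theta>2\eps\}}(r^{-p}\Theta+r^{-1}G^{p-1})=o(1)\,\nu(D)$.

Now $(W-s)^+\le(\Theta-2\eps)^+$ in $D$, and
$$\tau-\tau_s=\partial_t(W-s)^+-\dive(\one_{\{W>s\}}F).$$
Testing with $\zeta_r$ times a smooth function and letting $r\to0$, we get $\tau_s=\tau$ on $E$. The case $U(z)-V(z)>s$ is symmetric.

\smallskip
{\it Step 2. Wild points with bounded amplitudes.} Include in $\mathcal N$ the measures $\tau_s$, $s\in\mathbb Q$, and $|\nabla T_k(W)|^pdz$, $k\in\mathbb N$. The latter are locally finite by \eqref{k0}, and have zero derivative at $\tau$-a.e.\ wild point.

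Suppose that $\omega_n\to\omega<\infty$ along a subsequence. In the new coordinates the original function $W$ reads $c_n+\omega_nW_n$, where $W_n\to\bar W$ and, along a further subsequence, $c_n\to c\in[-\infty,\infty]$. If $c$ is finite and $\omega>0$, then Lemma \ref{blow}(ii) gives $\nabla\bar W=0$, and so $\partial_t\bar W=0$. In every case, therefore, $c_n+\omega_nW_n$ tends a.e.\ to a constant $c'\in[-\infty,\infty]$. For rational $s\ne c'$, the blow-up of $U\wedge(V+s)$ is that of $U$ or that of $V$. Hence $d_s(z)=1$, and $z$ is harmless.

\smallskip
{\it Step 3. Conclusion.} At $\tau$-a.e.\ point of $S=\{d_0<1\}$ we thus have $\omega_n\to\infty$. The constants subtracted from the rescaled $U$ and $V$ differ by a bounded amount, since otherwise $d_0(z)=1$ as above. So we may take them equal.

As $s/\omega_n\to0$, all the functions $U\wedge(V+s)$ have the same blow-up. Hence $d_s=d_0$ a.e.\ on $S$ for rational $s$, and by continuity $\tau_s\ge\tau':=d_0\one_S\tau$ for all real $s$. The measure $\tau'$ is singular with respect to Lebesgue measure. So this lower bound can be added to \eqref{k0}:
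$$
\int\varphi(s)(\tau_s-\tau')\,ds\ge\varphi(W)F\cdot\nabla W .
$$
We include $\tau'$ in $\mathcal N$, rescale, and pass to the limit. Both $\tau'$ and $\tau_0$ tend to $d_0(z)\bar\tau$, which gives \eqref{tp}.
\end{proof}

\section{The structure of two-phase pairs}\label{struct}

From now on the defect $f$ is fixed, and constants may depend on it.

\subsection{A logarithmic estimate}
For $h>0$ put
$$
e_h=\one_{\{W>0\}}\frac{h}{(h+W)^3}\,F\cdot\nabla W .
$$

\begin{lemma}\label{log}
For a two-phase pair, $\one_{\{W>0\}}$ and $\one_{\{W<0\}}$ are nondecreasing in $t$. The functions $e_h$ are bounded in $L^1_{\rm loc}$, uniformly in $h$, in terms of the local $L^\infty_tL^1_x$ norms of $U,V$. For $\eta\in C_c^\infty$,
\begin{equation}\label{eh}
\limsup_{h\to0}\int e_h\eta^2\le\big\langle\partial_t\one_{\{W>0\}},\eta^2\big\rangle .
\end{equation}
\end{lemma}

\begin{proof}
For $s>0$ we have $\tau_s-\tau_0=\partial_t(W^+\wedge s)-\dive(\one_{\{0<W<s\}}F)$. By approximation, \eqref{tp} applies to $\varphi(s)=2h(h+s)^{-3}\one_{\{s>0\}}$, and gives
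$$
\partial_t\frac{W^+}{h+W^+}-\dive\Big(\one_{\{W>0\}}\frac{hF}{(h+W)^2}\Big)\ge2e_h .
$$
Testing with $\eta^2$ and using \eqref{mono} and Young's inequality, we get
$$
\int e_h\eta^2\le-\int\frac{W^+}{h+W^+}\,\partial_t\eta^2+C\int_{\{W>0\}}\frac{h}{h+W}\,G^{p-2}|\nabla\eta|^2 .
$$
This is the uniform bound. Letting $h\to0$ gives \eqref{eh}, and with it the monotonicity.
\end{proof}

If the pair is entire and $\tau\ne0$, then neither $W^+$ nor $W^-$ vanishes identically, by \eqref{pm}. Consequently,
\begin{equation}\label{both}
\text{$W(t,\cdot)$ changes sign in a fixed ball for a.e.\ large $t$.}
\end{equation}

We shall need to remember the sign of $W$ after passing to a limit. A \emph{configuration} is a triple $(U,V,\chi)$, where $(U,V)$ is a limit of two-phase pairs $(U_n,V_n)$ and $\chi$ is the weak-$*$ limit of $\one_{\{W_n>0\}}$. Thus $0\le\chi\le1$, $\chi$ is nondecreasing in $t$, $\chi=1$ on $\{W>0\}$, and $\chi=0$ on $\{W<0\}$.

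\subsection{Regular and active cylinders}

\begin{lemma}\label{flat}
Let $(U_n,V_n,\chi_n)$ be configurations in a cylinder $K$, with $V_n\to\ell$, an affine function of $x$. Assume that either
$$
\text{\rm(a)}\ \ U_n\ge\ell+c\ \text{ for some }c>0,\qquad\text{or}\qquad\text{\rm(b)}\ \ U_n\to\ell\ \text{ and }\ \nabla\ell\ne0 .
$$
Then in any cylinder $K'\Subset K$, for large $n$, we have $\mu[V_n]=0$, and $\chi_n$ is a $\{0,1\}$-valued function of $t$ alone. The same holds with $U_n$ and $V_n$ exchanged.
\end{lemma}

\begin{proof}
The conclusion is stable under limits. By Lemma \ref{comp}(iii) and a diagonal argument, we may therefore assume $\chi_n=\one_{\{W_n>0\}}$.

\smallskip
{\it Case} (a). Take $\beta=\frac12$, $\lambda=1$ and a small $r_0$. We claim that, for large $n$, the oscillation of $V_n$ on $P_r(z)$ is at most $r^{1/2}$ for all $z\in K'$ and all dyadic $r\le r_0$.

Otherwise take the largest radius $r_n$ at which this fails, at a point $z_n$. Then $r_n\to0$, and the mean of $V_n$ on $P_{r_n}(z_n)$ is within $Cr_0^{1/2}<c/2$ of $\ell(z_n)$. Subtract this mean and rescale. Then $U_n\to+\infty$ locally uniformly, so $U_n\wedge V_n$ and $V_n$ have the same limit. Its measure satisfies $\bar\tau=(1-f)\bar\tau$, so it vanishes. This is impossible, as in Lemma \ref{blow}.

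The claim gives $|V_n-\ell|<c/2$ a.e.\ in $K'$. Hence $W_n>0$ there, and $\mu[V_n]=0$ by \eqref{pm}.

\smallskip
{\it Case} (b). For a two-phase pair, and a cylinder $D_r$ of radius $r$ and half-length $r^2$, put
$$
E(r,\xi,\xi')=\fint_{D_r}\big(b(\nabla U-\xi)+b(\nabla V-\xi')\big)+\frac{\tau(D_r)}{r^{N+1}},\qquad b(\eta)=|\eta|+|\eta|^{p-1}.
$$
We claim that there are $\theta,\eps_0>0$ with the following property. If $|\xi|$ and $|\xi'|$ lie between $|\nabla\ell|/2$ and $2|\nabla\ell|$, and $E(r,\xi,\xi')\le\eps\le\eps_0$, then $E(\theta r,\xi_1,\xi_1')\le\eps/2$ for some $\xi_1,\xi_1'$ within $C\eps$ of $\xi,\xi'$.

We argue by compactness, with $r=1$ and a sequence of pairs for which $\eps=\eps_j\to0$. Write $U_j=\ell_j+\eps_ju_j$ and $V_j=\ell_j'+\eps_jv_j$, where $\ell_j,\ell_j'$ are affine with slopes $\xi_j\to\xi$, $\xi_j'\to\xi'$, and $u_j,v_j$ have mean zero. Then
$$
\partial_tu_j-\dive J_j=\mu[U_j]/\eps_j,\qquad J_j=\eps_j^{-1}\big(a(\xi_j+\eps_j\nabla u_j)-a(\xi_j)\big).
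$$
Here $\nabla u_j$, $J_j$ and the right side have bounded mass, and so has $u_j$, by Poincar\'e's inequality and the equation. Testing with $\eta\,T_k(u_j)$ gives, locally and for $k\ge1$,
\begin{equation}\label{sh}
\sup_t\int|u_j|\le C,\qquad\int_{\{|u_j|<k\}}\big(|\nabla u_j|^2+\eps_j^{p-2}|\nabla u_j|^p\big)\le Ck .
\end{equation}
By the Gagliardo--Nirenberg inequality,
$$|\{|u_j|>k\}|\le C\min\big(k^{-1-2/N},\ \eps_j^{2-p}k^{1-p-p/N}\big).$$
H\"older's inequality on dyadic levels then gives $\int_{\{|u_j|>k\}}(|u_j|+|J_j|)\le Ck^{-1/N}$. Consequently $u_j$, $\nabla u_j$ and $J_j$ are locally equi-integrable, and both $\eps_j^{p-2}|\nabla u_j|^{p-1}$ and $J_j-Da(\xi)\nabla u_j$ tend to zero in $L^1_{\rm loc}$. Along a subsequence, $u_j\to\bar u$ in $L^1_{\rm loc}$ and
$$\bar u_t-\dive(Da(\xi)\nabla\bar u)=\bar\tau:=\lim\mu[U_j]/\eps_j .$$
The same holds for $v_j$ and its flux $J_j'$.

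We show that $\bar\tau=0$. Let $M_j=\eps_j^{-1}\|\ell_j-\ell_j'\|_{L^\infty(B_1)}$. If $M_j$ is bounded, then $\xi=\xi'$, and $W_j/\eps_j$ converges to a solution $\bar w$ of the homogeneous linear equation. By \eqref{pm}, $\bar w^+$ has source $f\bar\tau$. As $\bar w^+$ is a subsolution, $\bar\tau=0$.

If $M_j\to\infty$, then $W_j/(M_j\eps_j)$ converges to an affine function $L\ne0$. From \eqref{pm} we get $\dive(\one_{\{L>0\}}F_0)=0$ for a constant vector $F_0$ with $F_0\cdot\nabla L\ge c|\nabla L|^2$. So $L$ has no zero in $B_1$; say $L>0$. Locally, $\{W_j<0\}$ is then contained in $\{|u_j|+|v_j|>cM_j\}$, which has measure $o(1/M_j)$. On that set
$$(W_j^-+|F_j|)/\eps_j\le C(|u_j|+|v_j|+|J_j|+|J_j'|+M_j).$$
The equation for $W_j^-$ again gives $\bar\tau=0$.

Thus $\bar u$ and $\bar v$ are smooth, with uniform interior bounds. Testing the equation for $u_j-\bar u$ with $\eta\,T_k(u_j-\bar u)$ shows that $\nabla u_j\to\nabla\bar u$ in measure, hence in $L^1_{\rm loc}$, and likewise for $v_j$. With $\xi_1=\xi_j+\eps_j\nabla\bar u(0)$ and $\xi_1'=\xi'_j+\eps_j\nabla\bar v(0)$ we get $E(\theta,\xi_1,\xi_1')\le(C\theta+o(1))\eps_j$. This proves the claim.

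For large $n$, the claim can be iterated at every point of a neighbourhood of $K'$. By the first bound in \eqref{sh}, all these points are tame, so $\mu[V_n]=0$ there. Then $\nabla U_n,\nabla V_n\to\nabla\ell$ uniformly in $K'$. By \eqref{pm}, $W_n^+$ solves a uniformly parabolic linear equation, and the strong maximum principle gives the assertion on $\chi_n$.
\end{proof}

Until the end of Section \ref{fall} we take $\beta=1+\alpha$. We say that $P_r(z)=I\times B_r$ is \emph{calm}, with constant $c$, if
$$
\sup_{t\in I}\fint_{B_r}\big(|U-c|+|V-c|\big)\le\omega(r).
$$

\begin{lemma}\label{dich}
There is a dyadic $M\ge4$ with the following property. Suppose that, for a configuration, $P_r(z)$ is not calm while $P_{2r}(z),P_{4r}(z),\dots,P_{2Mr}(z)$ are calm. Let $\omega=\omega(r)$. Then one of the following holds:
\begin{itemize}
\item $P_r(z)$ is \emph{regular}: in $P_{2r}(z)$ we have $\tau=0$ and $|W|+rG\le M\omega$, and $\chi$ is a $\{0,1\}$-valued function of $t$ alone;
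\item $P_r(z)$ is \emph{active}:
$$
\tau(P_{Mr}(z))\ge\frac{\omega r^N}{M},\qquad\int_{P_{Mr}(z)}e_\omega\ge\frac{r^N}{M},\qquad|P_{Mr}(z)\cap\{W>0\}|\ge\frac{|P_r|}{M}.
$$
\end{itemize}
\end{lemma}

\begin{proof}
The statement is invariant under rescaling. Counterexamples with $M\to\infty$ converge, after subtraction of common constants, to an entire two-phase pair with growth $R^{1+\alpha}$.

If its measure is nonzero, then $\nabla W^+\not\equiv0$ by \eqref{both}. By lower semicontinuity the cylinders are eventually active.

If its measure is zero, both limits are affine in $x$, and their difference is constant by \eqref{pm}. They are not one and the same constant, because $K_1$ is not calm. So Lemma \ref{flat} applies. Together with the interior estimates for solutions, it shows that the cylinders are eventually regular.
\end{proof}

\subsection{Cutting out the sources}\label{cut}

Consider a configuration in $K_4$ with $\sup_t\int_{B_4}(|U|+|V|)\le C_1$, and let $\lambda\ge\lambda_0(C_1)$ be large. For $z\in K_2$, let $r(z)$ be the largest dyadic $r\le1$ such that $P_r(z)$ is not calm, and let $r(z)=0$ if there is none. Then $r(z)\le C\lambda^{-1/(N+2)}$, and Lemma \ref{dich} applies whenever $r(z)>0$.

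By Vitali's lemma, choose active cylinders $P_{r_i}(z_i)$, with $r_i=r(z_i)$ nonincreasing, such that the $P_{Mr_i}(z_i)$ are disjoint and the $P_{5Mr_i}(z_i)$ cover all $z$ with $P_{r(z)}(z)$ active. Put $P_i=P_{6Mr_i}(z_i)$ and $\omega_i=\omega(r_i)$, and let $c_i$ be the mean of $V$ on $P_i$. Lemmas \ref{comp}, \ref{log} and \ref{dich} give
\begin{gather}
\fint_{P_i}\Big(\frac{|V-c_i|}{\omega_i}+\Big(\frac{r_iG}{\omega_i}\Big)^{p-1}\Big)\le C,\qquad\sum_i\omega_ir_i^N\le M\tau(K_3)\le C,\label{s1}\\
S:=\sum_i\omega_ir_i^{N-1}\le M\lambda\sum_{j\ge0}2^{-j\alpha}\int_{K_3}e_{\omega(2^{-j})}<\infty .\label{s2}
\end{gather}

Take standard cut-offs $\eta_i\in C_c^\infty(P_i)$, equal to $1$ on $P_{5Mr_i}(z_i)$, and set
$$
\varphi_i=\eta_i\prod_{j<i}(1-\eta_j),\qquad\zeta=1-\sum_i\varphi_i,\qquad Z=K_2\cap\{\zeta>0\}.
$$
The $P_i$ of any one size have bounded overlap. Hence the derivatives of $\varphi_i$ obey the same bounds as those of $\eta_i$, and $|\nabla\zeta|^2\le C\sum r_i^{-2}\one_{P_i}$.

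If $z\in Z$ and $r(z)>0$, then $P_{r(z)}(z)$ is regular. Points with $r(z)=0$ are tame, and $G=W=0$ at almost all of them, by Lebesgue's theorem. Therefore
$$
\tau(Z)=0,\qquad G+|W|\le C\lambda\,r(z)^\alpha\quad\text{a.e.\ in }Z .
$$
The set $Z_j=\{z\in Z:r(z)\ge2^{-j}\}$ has a uniform neighbourhood on which $\tau=0$. Since $\tau(P_i)>0$, a smaller neighbourhood meets only finitely many $P_i$. There $\zeta$ is smooth and $U,V$ are solutions.

Any function that vanishes where $\zeta=0$, and also where $G+|W|$ is small, is supported in the closure of some $Z_j$. This justifies the computations below. Derivatives of order higher than $\nabla U,\nabla V$ are taken near $\bigcup_jZ_j$, and are set to zero elsewhere. From \eqref{s1},
\begin{equation}\label{s3}
\int_Z\Big(G^{p-1}\big(|\nabla\zeta|^2+|D^2\zeta|\big)+G|\zeta_t|\Big)\le CS,\qquad\sum_i\int G^{p-1}|\nabla\varphi_i|\le C .
\end{equation}
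Put $\cH=|\nabla U|^{\frac{p-2}2}|D^2U|+|\nabla V|^{\frac{p-2}2}|D^2V|$, each term being zero where its gradient vanishes. Then $|U_t|+|V_t|\le CG^{\frac{p-2}2}\cH$ a.e.\ in $Z$.

\begin{lemma}\label{dec}
We have $\zeta\cH\in L^2_{\rm loc}(K_2)$. The function $\tilde V=\zeta V+\sum_ic_i\varphi_i$ satisfies
$$
\partial_t\tilde V=\zeta V_t+\mathcal R\ \text{ in }K_2,\qquad\mathcal R=\sum_i(c_i-V)\partial_t\varphi_i,\qquad\|\mathcal R\|_{L^1}\le C\sum_i\omega_ir_i^N .
$$
\end{lemma}

\begin{proof}
Where $\nabla V\ne0$, each space derivative $w$ of $V$ solves $w_t=\dive(Da(\nabla V)\nabla w)$. Test with $(w-T_\delta(w))\zeta^2\eta^2$, where $\eta\in C_c^\infty(K_2)$, and let $\delta\to0$. Doing the same for $U$ gives
$$
\int\zeta^2\eta^2\cH^2\le C\int_Z\big(G^p|\nabla(\zeta\eta)|^2+G^2|\partial_t(\zeta\eta)|\big).
$$
This is finite by \eqref{s3}, because $G$ is bounded on $Z$.

Write $a=a(\nabla V)$. Cut $a$ off smoothly on $\{|\nabla V|\le2\delta\}$ and let $\delta\to0$. The extra term in the divergence is at most $C\zeta\cH\one_{\{\delta<|\nabla V|<2\delta\}}$, so that
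$$\dive(\zeta a)=\zeta V_t+a\cdot\nabla\zeta\quad\text{in }K_2 .$$
With $\zeta_j=1-\sum_{i\le j}\varphi_i$, the equation for $V$ gives
$$
\partial_t\Big(\zeta_jV+\sum_{i\le j}c_i\varphi_i\Big)=\zeta_j\tau+\dive(\zeta_ja)-a\cdot\nabla\zeta_j+\sum_{i\le j}(c_i-V)\partial_t\varphi_i .
$$
Let $j\to\infty$, using \eqref{s1}, \eqref{s3} and $\zeta\tau=0$.
\end{proof}

Part (ii) of the next lemma says that $V$ does not change in time on the interface, except through sources or through motion of the interface.

\begin{lemma}\label{frozen}
In the setting above, let $\chi=\one_{\{W>0\}}$.
\begin{enumerate}
\item[(i)] If $m\ge0$, the measure $m_*\,\partial_t\chi$ is locally finite in $K_2$.
\item[(ii)] Let $X\in W_0^{1,2N}(B_1;\R^N)$ have bounded divergence, and let $\vartheta\in C_c^\infty(-2,2)$. Then
$$
\Big|\int\chi\,\dive(VX)\,\vartheta'(t)\Big|\le C\Big(\partial_t\chi(K_3)+\sum_{j\ge0}2^{-j\alpha}\int_{K_3}e_{2^{-j(1+\alpha)}}\Big),
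$$
where $C$ depends on $C_1$ and on bounds for $\|X\|_{W^{1,2N}}$, $\|\dive X\|_\infty$ and $\|\vartheta\|_{C^1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi_h=\phi(W/h)$, where $\phi$ is smooth, $\phi=0$ on $(-\infty,1]$ and $\phi=1$ on $[2,\infty)$. Then $\phi_h\to\chi$, and $G^{p-2}|\nabla\phi_h|^2\le Ce_h\one_{\{h<W<2h\}}$. By Lemma \ref{log} and the Cauchy--Schwarz inequality,
\begin{equation}\label{van}
\int G^{\frac{p-2}2}|\nabla\phi_h|\,w\longrightarrow0\qquad\text{for all $w\in L^2$ with compact support.}
\end{equation}
We shall use this, locally, with $w=\zeta\cH$ and with $w=\one_ZG^{p/2}(1+|\nabla\zeta|)$.

On a.e.\ vertical line, $\tilde V$ is absolutely continuous and $\chi$ has at most one jump. Hence
\begin{equation}\label{prod}
\partial_t(\chi\tilde V)=\chi\,(\zeta V_t+\mathcal R)+\tilde V\partial_t\chi .
\end{equation}

(i) For $\psi\in C_c^\infty(K_2)$, integration by parts with $\phi_h$ in place of $\chi$, followed by \eqref{van}, gives $\int\chi\zeta V_t\psi=-\int\chi\,a\cdot\nabla(\zeta\psi)$. By \eqref{s1}, \eqref{s3} and \eqref{prod}, $\int\psi\tilde V\,d\partial_t\chi$ is bounded independently of $\lambda$. Since $\max r_i\to0$ as $\lambda\to\infty$, we have $\liminf\tilde V\ge m_*$. Fatou's lemma gives (i).

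(ii) Take $\lambda=\lambda_0$. Then $G\le C$ on $Z$, and $|\tilde V|\le C$, by summing along the calm cylinders. By approximation, we may assume $X\in C_c^\infty(B_1)$. Put $\Psi=\vartheta X$. Equality of mixed derivatives gives
\begin{equation}\label{jac}
\int\phi_h\big(V_t\dive(\zeta\Psi)-\nabla V\cdot\partial_t(\zeta\Psi)\big)=\int\zeta\,\Psi\cdot\big(\partial_t\phi_h\,\nabla V-V_t\nabla\phi_h\big).
\end{equation}

The last term on the right tends to zero by \eqref{van}. In the other one, $\partial_t\phi_h=h^{-1}\phi'(W/h)\dive F$. Let $b=\big(1-\phi(4|\nabla W|/|\nabla V|)\big)\nabla V$, with $b=0$ where $\nabla V=0$. Then $|\nabla V-b|\le C|\nabla W|$, and $|\nabla U|$ and $|\nabla V|$ are comparable where $b\ne0$. Moreover $b\otimes F$ is a $C^1$ function of $|\nabla U|^{\frac{p-2}2}\nabla U$ and $|\nabla V|^{\frac{p-2}2}\nabla V$. It follows that
$$
\big|\nabla V\dive F-\dive(b\otimes F)\big|\le CG^{\frac{p-2}2}|\nabla W|\,\cH .
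$$
We integrate the term $\dive(b\otimes F)$ by parts. By \eqref{van}, everything tends to zero except
$$-\int\zeta\,(\Psi\cdot b)\,h^{-2}\phi''(W/h)\,F\cdot\nabla W .$$
Its integrand is at most $C|\Psi|e_h$ in modulus. By \eqref{eh}, the right side of \eqref{jac} is thus bounded in modulus by $C\partial_t\chi(K_3)+o(1)$.

On the left side, again by \eqref{van},
$$
\int\phi_hV_t\,\nabla\zeta\cdot\Psi=-\int\phi_h\,a\cdot\nabla(\nabla\zeta\cdot\Psi)+o(1).
$$
This is bounded by $CS+o(1)$. For the term containing $D^2\zeta$, use \eqref{s3}. For the term containing $\nabla X$, note that $r(z)\le Cr_i$ on $Z\cap P_i$, since $\tau(P_i)>0$. So $G\le C\omega_i/r_i$ there, and the contribution of $P_i$ is at most $C\omega_ir_i^{N-1}\|\nabla X\|_{L^N}$. The term containing $\zeta_t$ is also bounded by \eqref{s3}. We arrive at
$$
\Big|\int\chi\big(\zeta V_t\dive\Psi-\zeta\nabla V\cdot\Psi_t\big)\Big|\le C\big(S+\partial_t\chi(K_3)\big).
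$$
Use \eqref{prod} in the first term. Then replace $\tilde V$ by $V$ and $\zeta$ by $1$, which costs $CS$ by \eqref{s1}. The result follows from \eqref{s2}, since $e_h$ and $e_{\lambda_0h}$ are comparable.
\end{proof}

\section{No decrease on a fixed interface}\label{fall}

\begin{proposition}\label{nofall}
Let $(U,V,\chi)$ be a configuration in a neighbourhood of $[-1,t_*]\times\overline B_3$. Assume that $\chi$ is independent of $t$ and that $m\ge0$ for $t<0$. Let $y\in W^{1,p}(B_2)$ satisfy
$$y(x)\ge\inf_{0<t<t_*}m(t,x)\quad\text{for a.e.\ }x .$$
Then, on a.e.\ line parallel to a coordinate axis, $\chi$ is a.e.\ constant on every closed segment contained in $B_1\cap\{y<0\}$.
\end{proposition}

\begin{proof}
Constants may now depend on the configuration and on $y$. They will not depend on the parameters $\eps$, $J$ and $\rho$ introduced below.

\smallskip
{\it Step 1. $\chi\in\{0,1\}$ a.e.\ on $\{y<0\}$.} Let $x$ be a density point of $\{0<\chi<1\}$. Cover $[-\frac12,t_*]\times\overline B_2$ by finitely many small cylinders, and apply Section \ref{cut} in each of them. No regular cylinder is centred on the vertical line through $x$.

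For large $\lambda$ this line also misses every $P_i$. Indeed, the $r_i$ are then small, and $\chi=1$ on a fixed fraction of the base of $P_i$. So $\zeta=1$ and $r(z)=0$ on the line. By Lemma \ref{dec}, for a.e.\ such $x$ the function $m(\cdot,x)=V(\cdot,x)$ is constant, hence nonnegative. Thus $y(x)\ge0$.

\smallskip
{\it Step 2. Points on the interface.} Suppose the assertion is false. Then there are $\delta>0$ and a set of parallel lines of positive measure, each containing a segment on which $y<-2\delta$ and $\chi$ is not constant. (If $N=1$ there is a single line.)

Given $\eps>0$, we may take these segments shorter than $\eps$, with rational endpoint coordinates. After discarding at most half of the lines, their union $\Sigma$ is compact, and $|\Sigma|\le C\eps$.

For small $\rho$, the continuous function $x\mapsto\fint_{B_\rho(x)}\chi$ takes the value $\frac12$ on most of these segments. Also, the supremum of $\fint_{B_\rho(x)}|y-y(x)|$ over a segment tends to zero in measure on the set of lines, because translations are continuous in $W^{1,p}$. So for every small dyadic $\rho$ we find a finite set $\mathcal X\subset\Sigma$, on $\rho$-separated lines, such that for $x\in\mathcal X$
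\begin{equation}\label{str}
\fint_{B_\rho(x)}\chi=\frac12,\qquad y<-\delta\ \text{ on nine tenths of }B_\rho(x).
\end{equation}
We can arrange that the measure $\pi=\rho^{N-1}\sum_{x\in\mathcal X}\delta_x$ satisfies
\begin{equation}\label{fro}
\pi(\R^N)\ge c,\qquad\pi(B_r(x'))\le Cr^{N-1}\quad\text{for all $x'$ and all }r\ge\rho .
\end{equation}
By Step 1, each of the sets $\{\chi=0\}$ and $\{\chi=1\}$ fills at least two fifths of $B_\rho(x)$.

\smallskip
{\it Step 3. The running minimum and its energy.} Let $v=m\wedge0$, continued by zero for $t<-1$, and let $L$ satisfy $v\ge-L$. For $\Lambda>4L$ and $x\in B_2$ put
$$
g(t,x)=\inf\{v(s,x')+\Lambda|x-x'|:\ s<t,\ x'\in B_3\}.
$$
Almost everywhere, $g$ is a countable infimum of translates of $v$ plus constants. So it is a supersolution, by Lemmas \ref{comp} and \ref{min}. It is $\Lambda$-Lipschitz in $x$, nonincreasing in $t$, and zero for $t\le0$. Mollifying $g_t\ge\Delta_pg$ in space at scale $|t-s|^{1/2}$ gives
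\begin{equation}\label{hol}
|g(t,x)-g(s,x)|\le C_\Lambda|t-s|^{1/2}
\end{equation}
locally in $B_2$. Since $g_t\le0$, each $g(t,\cdot)$ is $p$-superharmonic.

Let $\mathcal B_r(x,k)=\overline B_r(x)\times[k-2\Lambda r,k+2\Lambda r]$. We claim that there is a measure $\mathfrak e$ on $\R^N\times\R$, \emph{with mass bounded independently of $\Lambda$}, such that
\begin{equation}\label{en}
\int_{B_r(x)}|g(t,\cdot)-\tilde g|^p\le Cr^p\,\mathfrak e\big(\mathcal B_r(x,g(t,x))\big)
\end{equation}
whenever $B_r(x)\subset B_{3/2}$ and $0\le t\le t_*$. Here $\tilde g$ is the $p$-harmonic replacement of $g(t,\cdot)$ in $B_r(x)$.

Fix a smooth concave $\varphi$, with $\varphi\ge0$ on $B_{3/2}$ and $\varphi<-L$ near $\partial B_2$. For a partition $0=t_0<\dots<t_n=t_*$, let
$$g_i=g(t_i,\cdot)\wedge\varphi,\qquad g_{n+1}=(-L)\wedge\varphi,\qquad\sigma_i=-\Delta_pg_i\ge0 .$$
Put $\mathcal E(w)=\frac1p\int_{B_2}|\nabla w|^p$ and
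$$
\mathfrak e_n=\sum_{i=0}^n\one_{\{g_{i+1}(x)<k<g_i(x)\}}\,\sigma_i(dx)\,dk .
$$
The quantity $(a(\xi)-a(\eta))\cdot(\xi-\eta)$ is comparable to $\frac1p|\xi|^p-\frac1p|\eta|^p-a(\eta)\cdot(\xi-\eta)$. Since also $\int(g_i-g_{i+1})\,d\sigma_{i+1}\ge0$, we get
$$
\int(g_i-g_{i+1})\,d\sigma_i\le C\big(\mathcal E(g_i)-\mathcal E(g_{i+1})\big).
$$
So the mass of $\mathfrak e_n$ is at most $C\mathcal E(\varphi\wedge0)$.

Next let $\tilde g$ be the replacement of $g_j$ in $B_r(x)$, and let $h_i=\tilde g\vee g_i$ for $i\ge j$. Then $h_j=g_j$, $h_{n+1}=\tilde g$ and $h_i=g_i\vee h_{i+1}$. Therefore, by convexity,
$$
\mathcal E(h_i)-\mathcal E(h_{i+1})=\mathcal E(g_i)-\mathcal E(g_i\wedge h_{i+1})\le\int(g_i-h_{i+1})^+\,d\sigma_i .
$$
Summation gives
$$
c\int|\nabla(g_j-\tilde g)|^p\le\mathcal E(g_j)-\mathcal E(\tilde g)\le\mathfrak e_n\big(\{(x',k):\tilde g(x')<k<g_j(x')\}\big).
$$
Let $\mathfrak e$ be a weak limit of $\mathfrak e_n$ as the mesh tends to zero. Poincar\'e's inequality and the maximum principle give \eqref{en}.

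\smallskip
{\it Step 4. Contact levels.} For $x\in\mathcal X$, let $\cK_x$ be the set of levels $k\in(g(t_*,x),0)$ such that
$$\mathfrak e(\mathcal B_r(x,k))\le\Lambda^{p-1}r^N\qquad\text{for all }r\ge\rho .$$
By Vitali's lemma and \eqref{fro}, the pairs $(x,k)$ violating this inequality have $\pi\otimes dk$ measure at most $C\Lambda^{2-p}$. By \eqref{str}, $g(t_*,x)\le-\delta+\Lambda\rho$. Since $p>2$, for large $\Lambda$ and small $\rho$ we thus have
\begin{equation}\label{many}
\int|\cK_x|\,d\pi\ge c_1>0 .
\end{equation}

For $k\in\cK_x$, let $t_k$ be the first time at which $g(\cdot,x)=k$. We claim that, if $\Lambda$ is large enough, then
\begin{equation}\label{con}
m\ge k-\Lambda|\cdot-x|\ \text{ for }t<t_k,\qquad\inf_{(t_k-s,t_k)\times B_{2\rho}(x)}m\le k\ \text{ for all }s>0 .
\end{equation}
The first property is clear. The infimum defining $g(t_k,x)$ is approached, from $\{t<t_k\}$, at some point $(s',x')$, and $s'=t_k$ because $t_k$ is minimal. It suffices to prove that $r:=|x-x'|\le\rho$.

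Suppose this fails along a sequence $\Lambda\to\infty$, with $\rho,x,k$ arbitrary. Note that $r\le L/\Lambda$. Subtract $k$, and rescale about $(t_k,x)$ with radius $r$ and amplitude $\Lambda r$. Along a subsequence $x'\to\bar x$ with $|\bar x|=1$, and $g(t_k,\cdot)$ converges to a $1$-Lipschitz function $\ell$ with $\ell(0)=0$ and $\ell(\bar x)=-1$. By \eqref{en} and the definition of $\cK_x$, $\ell$ is $p$-harmonic in $\R^N$, hence affine.

The rescaled functions satisfy $U_n,V_n\ge\ell-o(1)$ for $t<0$. Let $\hat U,\hat V$ be limits in $\{t<0\}$ of $U_n\wedge(\ell+1)$ and $V_n\wedge(\ell+1)$. In view of the contact near $(0,\bar x)$, Lemma \ref{low}(iii) shows that one of them, say $\hat V$, equals $\ell$. By \eqref{wh}, $V_n$ is then locally bounded in $L^\infty_tL^1_x$, and $V_n\to\ell$. Likewise, either $U_n\to\ell$, or $U_n\ge\ell+c$ on $(-c,0)\times B_3$.

In both cases Lemma \ref{flat} shows that $\chi$ is constant on $B_{2r}(x)$. As $r>\rho$, this contradicts \eqref{str} and Step 1. So \eqref{con} holds. We now fix $\Lambda$, and let constants depend on it.

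By \eqref{con} and Lemma \ref{low}(ii), $\fint_{B_\rho(x)}|m-k|\le C\rho$ at times of order $\rho^2$ before $t_k$. Now $m=U$ on $\{\chi=0\}$ and $m=V$ on $\{\chi=1\}$, and each of these sets fills two fifths of $B_\rho(x)$. So Lemma \ref{low}(ii), with $C\rho$ in place of $\rho$, applies to both $U$ and $V$:
\begin{equation}\label{back}
\fint_{B_{2r}(x)}\big(|U-k|+|V-k|\big)(t_k-r^2,\cdot)\le Cr\qquad\text{for a.e. }r\in(C\rho,c).
\end{equation}

\smallskip
{\it Step 5. Choice of a scale.} Estimate \eqref{back} only concerns the past of $t_k$, so we need contacts that are followed by other contacts. Let $\cK_x^j$ be the set of $k\in\cK_x$ for which some $k'\in\cK_x$ satisfies
$$2^{-8(j+1)}\le t_{k'}-t_k\le2^{-8j}.$$
Let $\nu_x$ be the image of Lebesgue measure on $\cK_x$ under $k\mapsto t_k$. Put $H_j(x)=-\sum_I\nu_x(I)\log_2\nu_x(I)$, where $I$ ranges over the dyadic intervals of length $2^{-8j}$. By \eqref{hol}, $\nu_x(I)\le C|I|^{1/2}$, and hence
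$$(4j-C)|\cK_x|\le H_j(x)\le C(j+1).$$
Split each $I$ into $2^8$ subintervals. Apart from the last two that are charged, the charged ones carry only levels of $\cK_x^j$. Hence
$$H_{j+1}(x)-H_j(x)\le|\cK_x|\log_23+8|\cK_x^j| .$$
Sum over $j$, integrate, and use \eqref{many} together with $4-\log_23>2$. For every $J\ge1$ we find $j\in[J,CJ]$ such that
\begin{equation}\label{marg}
\int|\cK_x^j|\,d\pi\ge c_1/4 .
\end{equation}

Put $r_0=2^{-4(j+1)}$. Let $\mathcal T_x$ be the union of the intervals $|t-t_k|<r_0^2/4$, $k\in\cK_x^j$. It has at most $Cr_0^{-2}$ components. Take $\lambda=\Lambda_1r_0^{-\alpha}$ in the definition of $P_r$, with a large constant $\Lambda_1$. By \eqref{back} for $k'$, if $t\in\mathcal T_x$ then $P_r(t,x)$ is calm for $r_0/(32M)\le r\le r_0$.

Let $r(t,x)$ be the largest dyadic $r\le r_0$ for which $P_r(t,x)$ is not calm, or $0$ if there is none. If $r(t,x)\ge\rho$, this cylinder cannot be regular, by \eqref{str}. So it is active.

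Let $\alpha'=\alpha/(N+1)$. Suppose that $k\in\cK_x$, $(t_k,x)\in P_r(z)$, $\rho\le r\le r_0/8$, and $P_{8r}(z)$ is calm with constant $\bar c$. Then
\begin{equation}\label{lev}
|k-\bar c|\le Cr\,(r/r_0)^{\alpha'} .
\end{equation}
Indeed, Lemma \ref{comp}(i) and the second part of \eqref{con} give $k\ge\bar c-C\omega(r)$. The first part of \eqref{con} gives
$$\int_{B_r(x)}(k-\bar c-\Lambda|x'-x|)^+dx'\le C\omega(r)r^N .$$
Since $\omega(r)=\Lambda_1r(r/r_0)^\alpha$, these two bounds imply \eqref{lev}.

\smallskip
{\it Step 6. Levels reached in active cylinders.} For each dyadic $r\ge\rho$, consider the points $(t,x)$ with $x\in\mathcal X$, $t\in\mathcal T_x$ and $r(t,x)=r$. Choose a maximal family $z_i$ of them for which the $P_{Mr}(z_i)$ are disjoint. Then the cylinders $P_{2Mr}(z_i)$ cover all such points.

Apply \eqref{eh} with $\eta=1$ near $[0,t_*]\times\Sigma$, and with a spatial support of measure at most $C\eps$. Its right side is then at most $C\eps$. We fix $J$ large, depending on $\eps$, so that $r_0$ and all the $\omega(r)$ are small. Lemma \ref{dich} now shows that there are at most $C\eps r^{-N}$ points $z_i$ of size $r$.

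By \eqref{fro} and \eqref{lev}, the pairs $(x,k)$ with $k\in\cK_x^j$ and $(t_k,x)$ in one of the cylinders $P_{2Mr}(z_i)$ have $\pi\otimes dk$ measure at most
\begin{equation}\label{act}
\sum_{\rho\le r\le r_0}C\eps r^{-N}\cdot r^{N-1}\cdot r(r/r_0)^{\alpha'}\le C\eps .
\end{equation}

\smallskip
{\it Step 7. The remaining levels.} Remove these cylinders from $\mathcal T_x\times\{x\}$. What remains consists of $n_x$ intervals, where
$$
\int n_x\,d\pi\le Cr_0^{-2}+C\sum_{r\ge\rho}r^{-N}r^{N-1}\le C\big(r_0^{-2}+\rho^{-1}\big).
$$
For $t$ in these intervals, $P_{8\rho}(t,x)$ is calm.

By \cite{Bo}, there is $X\in W_0^{1,2N}(B_\rho(x))$ with $\dive X=\chi-\frac12$, whose norms are bounded after rescaling. By Step 2, $\int\chi\dive X=\int_{B_\rho(x)}(\chi-\frac12)^2\ge c\rho^N$. Put
$$
\kappa(t)=\frac{\int\chi\,\dive(V(t)X)}{\int\chi\,\dive X}.
$$
Let $\omega=\omega(\rho)$, and let $\bar\kappa$ be the mollification of $\kappa$ at the time scale $\theta=\omega^{2-p}\rho^p$. If $P_{8\rho}(t,x)$ is calm with constant $\bar c$, then $|\bar\kappa(t)-\bar c|\le C\omega$ by Lemma \ref{comp}(i).

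Apply Lemma \ref{frozen}(ii), rescaled to $P_\rho(t,x)$, to the pairs which define the configuration, after subtracting $\bar c$. Lemma \ref{comp}(iii) provides the required bound $C_1$. In the limit, the term $\partial_t\chi$ disappears, and we obtain
$$
|\bar\kappa(t+s)-\bar\kappa(t)|\le C\omega\rho^{-N}\,\mathfrak n\big(P_{4\rho}(t,x)\big)\qquad(0\le s\le\theta).
$$
Here $\mathfrak n$ is a weak limit, along those pairs, of $\sum_{i\ge0}2^{-i\alpha}e_{2^{-i(1+\alpha)}\omega}$. It does not depend on $(t,x)$, and by Lemma \ref{log} its mass is bounded independently of $\rho$.

Now use \eqref{lev} with $r=\rho$. The levels $k$ with $t_k$ in one of the $n_x$ intervals lie in an interval whose length is at most $C\rho(\rho/r_0)^{\alpha'}$, plus the oscillation of $\bar\kappa$. On intervals shorter than $\theta$ that oscillation is at most $C\omega$. Over the other intervals, the oscillations add up to at most $C\omega\rho^{-N}\mathfrak n(\R\times B_{4\rho}(x))$. After integration with respect to $\pi$, the remaining pairs $(x,k)$ therefore have measure at most
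$$
C\rho\,(\rho/r_0)^{\alpha'}\big(r_0^{-2}+\rho^{-1}\big)+C\omega/\rho .
$$
This tends to zero as $\rho\to0$, because $r_0$ ranges over a finite set once $J$ is fixed. Together with \eqref{marg} and \eqref{act}, it gives $c_1/4\le C\eps$. As $\eps$ is arbitrary, this is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{kato}}\label{end}

Suppose that the theorem fails. By Proposition \ref{def}, there is an entire two-phase pair with some defect $f>0$ and with $\tau\ne0$.

\medskip
{\it Step 1. Fixing the interface.} Let $\chi=\one_{\{W>0\}}$. Add a constant so that $m\ge0$ near a point of the support of $\tau$, and blow up again at a $\tau$-typical point there, by Proposition \ref{def}.

We have $\partial_t\chi(\R\times B_r)\le|B_r|$, while $\omega_n\to\infty$. So Lemma \ref{blow}(ii) shows that $\partial_t\chi$ is singular with respect to $\tau$. The same is then true of the measure $m_*\partial_t\chi$, which is locally finite by Lemma \ref{frozen}(i). Its rescalings therefore tend to zero.

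These rescalings are $(m_n)_*\partial_t\chi_n$, where $m_n\ge0$ is the rescaling of $m$ and $\chi_n=\one_{\{W_n>0\}}$. Let $m_n-c_n$ converge, and let $-c_n\to b\in[-\infty,\infty)$. By Lemma \ref{comp}(iii), the limit is an entire configuration, which we rename $(U,V,\chi)$, such that
\begin{equation}\label{fix}
\tau\ne0,\qquad m\ge b,\qquad\partial_t\chi=0\ \text{ in }\{m_*>b\}.
\end{equation}
After a translation, $\tau((-1,0)\times B_1)>0$. After adding a constant, $m\ge0$ in $(-2,3)\times B_3$ and $b\le0$.

\medskip
{\it Step 2. A stationary supersolution.} Let $y_k\in W_0^{1,p}(B_2)$ solve the obstacle problem for $-\Delta_p$ with obstacle $\one_{B_1}\inf_{1<t<2}(m(t,\cdot)\wedge k)$. The $y_k$ are $p$-superharmonic, increase with $k$, and satisfy $0\le y_k\le k$.

For a.e.\ $t\in(1,2)$, the function $y_k\wedge m(t)$ is a competitor. Hence $w=(y_k-m)^+$ satisfies $\int a(\nabla y_k)\cdot\nabla w\le0$. Testing the inequality for $m\wedge k$ with $w$, we find
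$$
\frac12\frac{d}{dt}\int_{B_2}w^2\le\int_{B_2}\big(a(\nabla m)-a(\nabla y_k)\big)\cdot\nabla w\le-c\Big(\int_{B_2}w^2\Big)^{p/2}.
$$
Since $p>2$, this bounds $\int w^2$ for $t>\frac32$, independently of $k$. So $y_k$ is bounded in $L^1$. By Lemma \ref{comp}, $y=1+\lim y_k$ is a time-independent supersolution in $\R\times B_2$, and
$$y\ge\inf_{1<t<2}m(t,\cdot)\quad\text{a.e.\ in }B_1 .$$

For $q>0$, the function $qy$ is a supersolution with measure $q^{p-1}\mu[y]$. By \eqref{k0} and Lemma \ref{comp}, the functions $h^{-1}\one_{\{0<V-qy<h\}}|\nabla V-q\nabla y|^p$ are bounded in $L^1_{\rm loc}$ for $h\le1$ and $q\le j$. Integrate in $q$ and let $h\to0$. By Fatou's lemma,
\begin{equation}\label{pic}
\one_{\{0<V<jy\}}\,\frac1y\,\Big|\nabla V-\frac Vy\nabla y\Big|^p\in L^1_{\rm loc}\qquad\text{for all }j\in\mathbb N .
\end{equation}
The same holds for $U$. These densities rescale in the same way as $\tau$.

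\medskip
{\it Step 3. The function $y$ is not negligible.} Apply Proposition \ref{def} to the family $U,V,y$, at a $\tau$-typical point $z\in(-1,0)\times B_1$. We include in $\mathcal N$ the measures \eqref{pic}, as well as
\begin{equation}\label{fam}
\mu[(V+h)\wedge qy],\qquad\mu[m\wedge(qy+h)]\qquad(q\in\mathbb Q_+,\ h\in\mathbb N).
\end{equation}
Let $U_n,V_n,m_n,y_n\ge0$ be the rescaled functions, with no constant subtracted. There are $c_n,c_n'\ge0$ such that $U_n-c_n$, $V_n-c_n$ and $y_n-c_n'$ converge to $\bar U$, $\bar V$ and $\bar y$. Along a subsequence, we may assume that each of $c_n$ and $c_n'$ either is identically zero or tends to infinity.

By \eqref{both}, $\bar U-\bar V$ changes sign in a cube $D\Subset B_R$ at a.e.\ late time. There are an interval $I$ of such times and a constant $c>0$ such that
$$m_n\ge k_n:=c\,(1+c_n)\quad\text{on }I\times B_{4R}.$$
This is clear if $c_n\to\infty$. If $c_n=0$, it follows from Lemma \ref{low}(i) for $\bar U$ and $\bar V$, and from Lemma \ref{comp}(iii).

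By \eqref{fix} and Lemma \ref{low}(i), the rescaled function $\chi_n$ is independent of time over $B_{4R}$, from the beginning of $I$ onwards. It takes each of the values $0$ and $1$ on a fixed fraction of $D$.

For each large $n$, apply Proposition \ref{nofall} after subtracting $k_n$ and rescaling, with a final time corresponding to the original time $t=2$. It shows that $\chi_n$ is constant on a.e.\ axis-parallel chord of $D$ on which $y_n<k_n$. If $y_n/k_n\to0$ in $W^{1,1}(D)$, this would apply to all but a vanishing fraction of the chords in each direction. Then $\chi_n$ would be asymptotically constant in $L^1(D)$, which is false. Only two cases remain:
$$
\text{(A)}\ \ c_n=c_n'=0\ \text{ and }\ \bar y\not\equiv0;\qquad\text{(B)}\ \ c_n'\to\infty\ \text{ and }\ c_n/c_n'\to q_*\in[0,\infty).
$$

\medskip
{\it Step 4. Conclusion.} In case (A), $\bar y$ is locally bounded away from zero, by Lemma \ref{low}(i). The measures \eqref{pic} have zero derivative at $z$, because $\tau$ is singular. By Fatou's lemma,
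$$\nabla\log\bar U=\nabla\log\bar y=\nabla\log\bar V\quad\text{in }I\times B_R .$$
So $\bar U/\bar V$ is independent of $x$ there, and $\bar U-\bar V$ cannot change sign in $D$. This is a contradiction.

In case (B), let $d=\frac{d\mu[y]}{d\tau}(z)<\infty$. If $q>q_*$, the blow-up of $(V+h)\wedge qy$ is that of $V$. So the first measure in \eqref{fam} has derivative $1$ at $z$, for every $h$. Letting $h\to\infty$ and using \eqref{fatou}, we get
$$q^{p-1}d\ge1\qquad\text{for all rational }q>q_* .$$
In particular $q_*>0$. If $q<q_*$, the blow-up of $m\wedge(qy+h)$ is that of $qy$. So the second measure in \eqref{fam} has derivative $q^{p-1}d$ at $z$. As $h\to\infty$ it converges to $\mu[m]=(1-f)\tau$, and \eqref{fatou} gives
$$q^{p-1}d\le1-f\qquad\text{for all rational }0<q<q_* .$$
Letting $q\to q_*$ yields $1\le1-f$. This contradiction proves Theorem \ref{kato}, and with it Theorem \ref{main}.\qed

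\section{Some consequences and remarks}\label{further}

\subsection{Dependence on the data}
Let $u_\mu$ denote the renormalized solution with datum $\mu\in\cM^+$.

\begin{corollary}
Let $p>2$.
\begin{enumerate}
\item[(i)] If $\mu_n\to\mu$ tightly in $\cM^+$, then $u_{\mu_n}\to u_\mu$ in $L^1(Q)$.
\item[(ii)] For $\mu,\nu\in\cM^+$ and a.e.\ $t$, we have $\|(u_\mu-u_\nu)^+(t)\|_{L^1(\Omega)}\le\|(\mu-\nu)^+\|$. In particular, $\mu\le\nu$ implies $u_\mu\le u_\nu$.
\end{enumerate}
\end{corollary}

\begin{proof}
By uniqueness, each $u_{\mu_n}$ is a limit of solutions with smooth data, and so satisfies \eqref{apr}. These bounds make the sequence equi-integrable in $Q$. The existence argument shows that each of its limit points is a renormalized solution with datum $\mu$. This proves (i).

For (ii), approximate $\mu\wedge\nu$, $(\mu-\nu)^+$ and $(\nu-\mu)^+$ separately by smooth functions. Then use the classical $L^1$ contraction and (i).
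\end{proof}

In particular, all tight approximations of $\mu$ by nonnegative data, including the one used in \cite{PP}, converge to the same solution, and no subsequence is needed.

\subsection{Scope of the method}
Theorem \ref{kato} is local, and applies to all supersolutions that are locally in $L^\infty_tL^1_x$. No regularity of $\partial\Omega$ and no capacity theory was used.

We do not treat signed data, exponents $p<2$, or the general operators $a(t,x,\xi)$ of \cite{PP}. The sign of the measure is what makes the running minimum a supersolution. Translation invariance enters there and in Lemma \ref{dec}, and the homogeneity of $\Delta_p$ is used in Section \ref{end}.

\end{document}
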